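\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\wt}{\widetilde}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Localization at arbitrary nonlinearity]{Long time Anderson localization at arbitrary nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

The subject of this paper is the cubic lattice Schr\"odinger equation with a random potential,
\begin{equation}\label{eq}
i\dot q_j=v_jq_j+\eps\sum_{l\sim j}q_l+\beta|q_j|^2q_j,\qquad j\in\Z^d,
\end{equation}
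in any dimension $d\ge1$. The variables $V=\{v_j\}$ are independent and uniformly distributed in $[0,1]$, and $l\sim j$ denotes nearest neighbors. The hopping $\eps>0$ is small. The coupling $\beta\in\R$ is \emph{not} assumed to be small.

For $\beta=0$ the spectrum is almost surely pure point \cite{GMP,FS,AM}, so every $\ell^2$ solution satisfies
\begin{equation}\label{loc}
\lim_{j_0\to\infty}\ \sup_{t\in\R}\sum_{|j|>j_0}|q_j(t)|^2=0 ,
\end{equation}
where $|j|$ is the maximum norm. Wang and Zhang \cite{WZ} took \eqref{loc} as the meaning of Anderson localization for $\beta\ne0$. They proved a finite time version of it when $d=1$ and both $\eps$ and $\beta$ are small, up to times $(\eps+|\beta|)^{-A}$ with $A$ arbitrary. We remove the smallness of the nonlinearity, in every dimension and for all initial data at once, and we obtain a propagation bound that holds for all time.

Equation \eqref{eq} is globally well posed in $\ell^2$ and conserves the mass $\sum|q_j|^2$. Multiplying $q$ by a constant only rescales $\beta$. We therefore normalize
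\begin{equation}\label{norm}
\sum_j|q_j|^2\le1,\qquad |\beta|\le b,
\end{equation}
where $b$ is an arbitrary fixed number. Put
\begin{equation}\label{time}
L=\log\frac1\eps,\qquad T_\eps=\exp(cL\log L)=\eps^{-c\log\log(1/\eps)} .
\end{equation}
The constant $c=c(d)>0$ is fixed in section 2. Note that $T_\eps$ exceeds every power of $1/\eps$ as $\eps\to0$.

\begin{theorem}\label{T1}
Let $d\ge1$, $b>0$ and $0<\eps<\eps_0(d,b)$. There is a random variable $\nu=\nu(\eps,V)\ge1$, with $\PP(\nu>s)\le C(d)e^{-s}$, such that the following holds almost surely. For all $\beta$ and all solutions satisfying \eqref{norm}, all $j_0\ge0$ and all $t\in\R$,
\begin{equation}\label{tail}
\sum_{|j|>j_0+N}|q_j(t)|^2\le\sum_{|j|>j_0}|q_j(0)|^2+\eps^{1/2},
\end{equation}
where
\[
N=L^{d+4}\bigl(\nu+\log(2+j_0)\bigr)+\frac{|t|}{T_\eps}.
\]
If moreover $\sum|j|^2|q_j(0)|^2<\infty$, then
\begin{equation}\label{speed}
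\limsup_{|t|\to\infty}\frac1{|t|}\Bigl(\sum_j|j|^2|q_j(t)|^2\Bigr)^{1/2}\le\frac1{T_\eps}.
\end{equation}
\end{theorem}

So up to time $T_\eps$ the front of a wave packet advances by only a power of $\log(1/\eps)$, and its speed over longer times is smaller than every power of $\eps$. The elementary bound on the speed is $O(\eps)$. Theorem \ref{T1} rests on the fact that the mass at each individual site is nearly conserved. This is a Nekhoroshev theorem for the infinite lattice.

\begin{theorem}\label{T2}
Let $0<\eps<\eps_0(d,b)$, $\kappa=1/(8d)$ and $r=\exp(L^\kappa/4d)$. With probability at least $1-\exp(-L^\kappa/2)$, for all $\beta$ and all solutions satisfying \eqref{norm},
\[
\sum_{|j|\le r}\Bigl||q_j(t)|^2-|q_j(0)|^2\Bigr|\le e^{-\sqrt L}\qquad\text{for }|t|\le T_\eps .
\]
\end{theorem}

If the hopping decays at infinity like any power, however small, the spreading is slower than every power of $t$. No smallness is needed.

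\begin{theorem}\label{T3}
Replace $\eps\sum_{l\sim j}q_l$ in \eqref{eq} by $\sum_{l\sim j}\eps_{jl}q_l$, where $\eps_{jl}=\eps_{lj}$ is real and $\eps_{jl}=O(|j|^{-\tau})$ for some $\tau>0$. Then almost surely, for every $\beta$ and every initial datum with $\sum|j|^2|q_j(0)|^2<\infty$,
\[
\sum_j|j|^2|q_j(t)|^2\le t^{C(d,\tau)/\log\log t}\qquad\text{for all large }t.
\]
\end{theorem}

In all three theorems the datum may be chosen after the potential. This is the source of the difficulty. The frequency of the site $j$ is $\om_j=v_j+\beta|q_j|^2$. If $\beta$ is of order one, the datum can put these frequencies in exact resonance, whatever $V$ is. The method of \cite{WZ} avoids small divisors by excluding potentials, and it cannot avoid these.

We recall what was known. Localized quasi-periodic or almost periodic solutions were constructed in \cite{FSW,BW2,LW}. Long time bounds were proved in \cite{BFG,WZ,CSZ}, and for quasi-periodic potentials on $\Z^d$ in \cite{CSW}. In particular Cong, Shi and Zhang \cite{CSZ} reach, for $d=1$, times of order $\exp(c\log^2\frac1{\eps'}/\log\log\frac1{\eps'})$ with $\eps'=\eps+|\beta|$. This is longer than $T_\eps$ if $\beta$ is as small as $\eps$, and gives nothing if $\beta$ is of order one. Bourgain and Wang \cite{BW1} bounded the second moment by a small power of $t$ for a weak nonlinearity that decays in space. The preprint \cite{CS} addresses the same question without decay, again for weak nonlinearity. Theorem \ref{T3} is a counterpart of \cite{BW1} with a constant nonlinearity of any size.

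The results we know for strong nonlinearity are of a different kind. Bambusi \cite{Bam} treats data close to a breather. De Roeck and Huveneers \cite{DH} treat data that are typical for a Gibbs measure. De Roeck, Giacomin, Hannani and Huveneers \cite{DGHH} bound from below the maximum of a packet of any energy, in a chain without linear hopping. They point out that this does not prevent the packet from wandering, and they regard the second moment as probably out of reach. To our knowledge, \eqref{speed} is the first bound on the second moment for \eqref{eq}, with $\beta$ of order one and arbitrary data, that improves on the elementary one.

The proof has three steps. First, since the mass is finite, only few sites can have $\om_j$ far from $v_j$. So at any instant the resonances form finite clusters, each enclosed in a non-resonant shell. The shells depend on the solution, unlike the barriers of \cite{BW1,WZ}. Second, as long as a shell lasts, the energy inside it is nearly conserved, and convexity confines the actions there. This is the classical argument of \cite{Ne,BG,Po}. Third, a shell could be eroded from the outside. We exclude this by an induction on time scales, which gains a fixed large factor in time at each step inward. The normal form with smooth cutoffs in section 2 follows \cite{DH}.

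Two limitations should be stated. We do not decide whether \eqref{loc} holds for $\beta\ne0$. Nor do we prove, for constant hopping, the conjecture of \cite{WZ} that the front moves like $t^{0+}$ (see also \cite{CSZ}, and \cite{Bas,PS,FKS} for heuristics and numerics). The exponent $\log\log(1/\eps)$ arises as follows. Resonances of order $A$ may form clusters of $e^{CA}$ sites, and the confinement argument needs this number to be below $\log(1/\eps)$. We do not know whether the exponent is optimal.

\section{Structure of the normal form}

Write $I_j=|q_j|^2$, $h_j=v_jI_j+\frac\beta2I_j^2$ and $\om_j=v_j+\beta I_j$. The Hamiltonian is
\[
H=H_0+\eps P,\qquad H_0=\sum_jh_j,\qquad P=\sum_j\sum_{l\sim j}a_{jl}\,q_j\bar q_l .
\]
For \eqref{eq} we have $a_{jl}=1$. With Theorem \ref{T3} in mind we allow any $a_{jl}=a_{lj}\in[-1,1]$. Along solutions $\dot f=\{f,H\}$, where
\[
\{f,g\}=-i\sum_j\Bigl(\frac{\partial f}{\partial q_j}\frac{\partial g}{\partial\bar q_j}-\frac{\partial f}{\partial\bar q_j}\frac{\partial g}{\partial q_j}\Bigr).
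\]

Let $B_r(j)$ be the set of sites $l$ with $|l-j|\le r$. For $\Lambda\subset\Z^d$, let $\partial\Lambda$ be the set of sites of $\Lambda$ having a nearest neighbor outside $\Lambda$. Given an integer $A\ge1$, let $\cK$ be the set of nonzero vectors $k=\{k_j\}_{j\in\Z^d}$ with integer entries such that
\begin{itemize}
\item $\sum k_j=0$ and $\sum|k_j|\le2A$;
\item $\supp k$ lies in a connected set of at most $A+1$ sites.
\end{itemize}
There are exponentially many connected sets of a given size through a given site, and exponentially many such vectors on each. Hence
\begin{equation}\label{count}
\#\{k\in\cK:\ \supp k\subset B_A(j)\}\le e^{C_1A},\qquad C_1=C_1(d).
\end{equation}
We call a site $j$ \emph{$\delta$-nonresonant for $\om$} if $|k\cdot\om|\ge\delta$ for every $k$ counted in \eqref{count}.

From now on
\begin{equation}\label{par}
c_0=\frac1{20d(C_1+1)},\qquad A=\lfloor c_0\log L\rfloor,\qquad T=\eps^{-A/2},\qquad K=e^{A^3},
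\end{equation}
and $c=c_0/4$ in \eqref{time}. We always assume \eqref{norm}, and that $\eps$ is small depending on $d$ and $b$. Constants $C$ depend only on $d$ and $b$. Note that
\begin{equation}\label{sizes}
e^{(C_1+1)A}\le L^{1/20d},\qquad K\le\exp(L^{1/10}),\qquad T\ge L^{d+4}\,T_\eps .
\end{equation}

The normal form is used only through the following two approximate conservation laws.

\begin{proposition}\label{cons}
Let $\eps^{1/6}\le\delta\le1$ and $\mu=\eps\delta^{-3}$, so that $\mu\le\eps^{1/2}$. Let $q$ be a solution, $J$ a time interval of length at most $T$, and $t_0,t\in J$.

{\rm(i)} Let $\xi:\Z^d\to\R$ be constant outside a finite set, and let $\xi^*_j$ be its oscillation on $B_{A+1}(j)$. Suppose that $|k\cdot\om(s)|\ge\delta$ for all $s\in J$ and all $k\in\cK$ with $k\cdot\xi\neq0$. Then
\[
|\xi\cdot I(t)-\xi\cdot I(t_0)|\le K\mu\,\sup_{s\in J}\ \xi^*\cdot I(s).
\]

{\rm(ii)} Let $\Lambda$ be finite. Suppose that every site of $\partial\Lambda$ is $\delta$-nonresonant for $\om(s)$, for all $s\in J$. Then
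\[
\Bigl|\sum_{j\in\Lambda}\bigl(h_j(t)-h_j(t_0)\bigr)\Bigr|\le K\mu|\Lambda| .
\]
\end{proposition}

\begin{proof}
We say that $f$ has \emph{harmonic} $k$ if $f(\{e^{i\theta_j}q_j\})=e^{ik\cdot\theta}f(q)$ for all $\theta$. In that case
\begin{equation}\label{harm}
\{G,f\}=i\,(k\cdot\nabla_IG)\,f\qquad\text{for }G=G(I).
\end{equation}
Two functions of harmonic $0$ depend on $I$ only, so they commute.

A \emph{term of order $n$} is a smooth function $f$ together with a connected set $X_f$ of at most $n+1$ sites, with the following properties. The function depends only on the variables in $X_f$ and vanishes to second order at $q=0$. It has a harmonic $k_f$, supported in $X_f$, whose entries have sum $0$ and absolute sum at most $2n$. Thus $k_f\in\cK\cup\{0\}$ if $n\le A$.

The monomials of $P$ are terms of order $1$, and $h_j$ is a term of order $0$. If $f,g$ have orders $n,n'$, then $\{f,g\}=0$ unless $X_f\cap X_g\ne\emptyset$. In that case $\{f,g\}$ is a term of order $n+n'$, with set $X_f\cup X_g$ and harmonic $k_f+k_g$.

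\medskip\noindent\textbf{The construction.}
We keep $\delta$ fixed and work with formal power series in $\eps$. We look for $F=\sum_{n=1}^A\eps^nF_n$ and $Z=\sum_{n=1}^A\eps^nZ_n$ such that, with $\cD=\{\cdot,F\}$,
\begin{equation}\label{nf}
e^{\cD}H=H_0+Z\pmod{\eps^{A+1}}.
\end{equation}
The sums over the lattice are locally finite, so all brackets are well defined. The coefficient of $\eps^n$ in $e^\cD H$ is $\{H_0,F_n\}+R_n$. Here $R_1=P$. For $n\ge2$, $R_n$ is a combination, with coefficients at most $1$, of the brackets
\[
\{\cdots\{Y,F_{n_1}\},\dots,F_{n_m}\},\qquad m\ge1,\quad n'+n_1+\dots+n_m=n,
\]
where $Y=\{H_0,F_{n'}\}$, or $Y=P$ and $n'=1$. By induction, $R_n$ is a sum of terms of order $n$.

Fix a function $\chi$ with compact support in $(-1,1)$, equal to $1$ near $0$, and with $|\chi^{(m)}|\le C^{m+1}(m!)^2$ for all $m$. Put $\psi(s)=(1-\chi(s))/s$. Summing over the terms $f$ of $R_n$, define
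\begin{equation}\label{ZF}
Z_n=\sum_f\chi\Bigl(\frac{k_f\cdot\om}\delta\Bigr)f,\qquad
F_n=\frac i\delta\sum_f\psi\Bigl(\frac{k_f\cdot\om}\delta\Bigr)f .
\end{equation}
By \eqref{harm}, $\{H_0,F_n\}=-\sum_f(1-\chi(k_f\cdot\om/\delta))f$, which gives \eqref{nf}. A term of $Z$ with harmonic $k$ vanishes in a neighborhood of every point where $|k\cdot\om|\ge\delta$.

\medskip\noindent\textbf{Size of the terms.}
Let $\|f\|_m=\max_{|\alpha|\le m}\delta^{|\alpha|}\sup|\partial^\alpha f|$, with derivatives in $q,\bar q$ and the supremum over $|q_j|\le1$. Let $m\le A+4$ and $M=(CA)^{CA}$. By the Leibniz and chain rules, multiplication by $\chi$, $1-\chi$ or $\psi$, evaluated at $k\cdot\om/\delta$, increases $\|\cdot\|_m$ by a factor at most $M$. Also
\[
\|\{f,g\}\|_m\le M\delta^{-2}\|f\|_{m+1}\|g\|_{m+1}
\]
for terms of order at most $A$.

A term of $R_n$ is built from $n$ monomials of $P$ by $n-1$ brackets and at most $2n-2$ such multiplications. Each bracket is taken with a term of $F$, which carries the factor $\delta^{-1}$ of \eqref{ZF}. Therefore
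\begin{equation}\label{est}
\|f\|_{A+4-n}\le M^{3n}\delta^{-3n+3},\qquad \|g\|_{A+4-n}\le M^{3n}\delta^{-3n+2}
\end{equation}
for the terms $f$ of $Z_n$ and $g$ of $F_n$.

Next we count terms. Suppose two families, of total order at most $A+1$, have at most $N$ and $N'$ members whose set contains any given site. Then their nonzero brackets form a family with at most $(A+3)NN'$ such members. There are at most $C^n$ ways of nesting the brackets at order $n$. So at most $(CA)^{Cn}$ terms of order $n$ involve a given site. All constants below are thus at most
\[
K'=(CA)^{CA^2}\le K/3 .
\]

\medskip\noindent\textbf{Dressed observables.}
Let $G=\sum_{n=0}^A\eps^nG_n$ depend on finitely many variables. Write $[\,\cdot\,]_A$ for truncation after order $A$, and set
\[
\wt G=[e^{-\cD}G]_A=\sum_{n=0}^A\eps^n\wt G_n .
\]
By the Jacobi identity, $\{e^{-\cD}G,H\}=e^{-\cD}\{G,e^\cD H\}$. With \eqref{nf} this gives the exact identity
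\begin{equation}\label{dress}
\{\wt G,H\}=\bigl[e^{-\cD}\{G,H_0+Z\}\bigr]_A+\eps^{A+1}\{\wt G_A,P\}.
\end{equation}
The coefficients of $e^{-\cD}$ are differential operators. So the first summand vanishes at a point $q$ if the coefficients of $[\{G,H_0+Z\}]_A$ vanish near $q$.

\medskip\noindent\textbf{Proof of (i).}
The mass is conserved, so we may subtract a constant and assume that $\xi$ has finite support. Take $G=\xi\cdot I$. By \eqref{harm}, $\{G,H_0+Z\}$ is obtained from $Z$ by multiplying each term $f$ by $i\,k_f\cdot\xi$. By hypothesis it vanishes near $q(s)$ for $s\in J$. Hence $\frac d{ds}\wt G=\eps^{A+1}\{\wt G_A,P\}$ on $J$.

For $n\ge1$, each contribution to $\wt G_n$ begins with a bracket $\{G,g\}=i(k_g\cdot\xi)g$, where $g$ is a term of $F$. So it equals $k_g\cdot\xi$ times a term $f$ of order $n$ with $X_f\supset X_g$. By \eqref{est}, $\|f\|_3\le M^{Cn}\delta^{-3n+2}$. Since $f$ vanishes to second order at $0$,
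\[
|f(q)|\le CA\,\delta^{-2}\|f\|_2\sum_{j\in X_f}I_j .
\]
Moreover $|k_g\cdot\xi|\le2A\xi_j^*$ for every $j\in X_f$. The same applies to $\{\wt G_A,P\}$, with one more bracket. Summing over the terms, we obtain
\[
|\wt G-G|\le K'\mu\,\xi^*\cdot I,\qquad \Bigl|\frac d{ds}\wt G\Bigr|\le K'\mu^{A+1}\xi^*\cdot I .
\]
Since $T\mu^A\le1$, (i) follows.

\medskip\noindent\textbf{Proof of (ii).}
Let $G$ be the sum of those terms of $H_0+Z$ whose set is contained in $\Lambda$. In particular $G_0=\sum_{j\in\Lambda}h_j$. Since $\{G,G\}=0$, the series $[\{G,H_0+Z\}]_A$ is a sum of brackets $\{f,g\}$ of total order at most $A$, with
\[
X_f\subset\Lambda,\qquad X_g\not\subset\Lambda,\qquad X_f\cap X_g\neq\emptyset .
\]
The connected set $X_f\cup X_g$ has at most $A+1$ sites and contains some $j\in\partial\Lambda$. So $k_f$ and $k_g$ are supported in $B_A(j)$. If one of them is nonzero, the corresponding term vanishes near $q(s)$. If both are zero, the terms commute. Again only the last summand of \eqref{dress} remains.

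Every term of $\wt G$ has a set that meets $\Lambda$. So \eqref{harm} and \eqref{est} give
\[
|\wt G-G_0|\le K'\mu|\Lambda|,\qquad\Bigl|\frac d{ds}\wt G\Bigr|\le K'\mu^{A+1}|\Lambda| ,
\]
and (ii) follows.
\end{proof}

The estimates are local. The bound $|a_{jl}|\le1$ was used only within distance $2A+2$ of the bonds along which $\xi$ varies in case (i), and of $\Lambda$ in case (ii).

\section{Analysis and estimates of the resonant clusters}

This section is deterministic. Set
\begin{equation}\label{par2}
\begin{gathered}
\rho=e^{-(C_1+1)A},\qquad \eta=\frac\rho{4A},\qquad\sigma=\exp(-L^{3/4}),\\
n_0=\lceil L^{1/8d}\rceil,\qquad D=n_0(A+1).
\end{gathered}
\end{equation}
Partition $\Z^d$ into cubes of side $A+1$, called \emph{blocks}. Two cubes of a partition are \emph{adjacent} if they touch, possibly at a corner. A \emph{path} is a sequence of distinct cubes, each adjacent to the next.

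A block is \emph{regular} if all its sites are $2\rho$-nonresonant for $V$. It is \emph{shielded} if every path of $n_0$ blocks starting from it contains fewer than $n_0/4$ irregular blocks. Both notions depend only on $V$ and $\eps$.

Our first lemma says that no distribution of the mass can connect a shielded block to infinity by resonances.

\begin{lemma}\label{shell}
Let $j$ lie in a shielded block. For every $q$ satisfying \eqref{norm} there is a set $\Lambda$, with $j\in\Lambda\subset B_D(j)$, such that all sites of $\partial\Lambda$ are $\frac32\rho$-nonresonant for $\om=V+\beta I$.
\end{lemma}

\begin{proof}
At most $b/\eta$ sites satisfy $|\beta|I_l>\eta$. Call a block \emph{occupied} if it contains such a site or is adjacent to a block that does. By \eqref{sizes}, the number of occupied blocks is at most $3^db/\eta<n_0/4$.

Let $\mathcal C$ be the set of blocks that can be reached from the block of $j$ by a path whose blocks, apart from the first, are irregular or occupied. Such a path has fewer than $n_0$ blocks, since otherwise $n_0-1<n_0/4+n_0/4$. Let $\Lambda$ be the union of the blocks of $\mathcal C$ and of those adjacent to them. Then $\Lambda\subset B_D(j)$.

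A site $l\in\partial\Lambda$ lies in a block which is adjacent to $\mathcal C$ but not in $\mathcal C$. This block is regular and unoccupied. For $k\in\cK$ supported in $B_A(l)$ we get $|k\cdot\om|\ge2\rho-2A\eta=\frac32\rho$.
\end{proof}

Inside $\Lambda$ the frequencies may satisfy any number of resonances. The next lemma confines them as long as the shell survives. Its hypothesis allows changes of size $\eta$, and its conclusion gives the much smaller size $\sigma$.

\begin{lemma}\label{trap}
Let $j$ lie in a shielded block, and let $J=[t_0,t_1]$ have length at most $T$. If
\begin{equation}\label{hyp}
|\om_l(t)-\om_l(t_0)|\le\eta\qquad\text{for all }l\in B_{D+A}(j),\ t\in J,
\end{equation}
then $|\om_j(t)-\om_j(t_0)|\le\sigma$ for all $t\in J$.
\end{lemma}

\begin{proof}
Take $\Lambda$ from Lemma \ref{shell} at time $t_0$. By \eqref{hyp}, the sites of $\partial\Lambda$ remain $\rho$-nonresonant on $J$. By \eqref{par2}, $|\Lambda|\le(2D+1)^d\le L^{1/7}$. By \eqref{count} and \eqref{sizes}, the number $m$ of vectors $k\in\cK$ supported in $\Lambda$ is at most $L^{1/5}$.

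\medskip\noindent\textbf{Choice of the threshold.}
One of the intervals $[\sigma^{p+1},\sigma^p)$, $1\le p\le m+1$, contains none of the $m$ numbers $|k\cdot\om(t_0)|$. Put $\delta=\sigma^p/2$. Since $(m+2)L^{3/4}\le L/6$, we have
\[
\eps^{1/6}\le\delta\le\sigma\le\rho .
\]
Each $k\in\cK$ supported in $\Lambda$ satisfies one of
\[
|k\cdot\om(t_0)|<2\sigma\delta,\qquad |k\cdot\om(t_0)|\ge2\delta .
\]
Call the vectors of the first kind \emph{resonant}. Let $E\subset\R^\Lambda$ be their span and $\Pi$ the orthogonal projection on $E$. We use the Euclidean norm on $\R^\Lambda$, and write $\om^0=\om(t_0)|_\Lambda$.

If $E\ne0$, choose a basis of $E$ consisting of $n\le|\Lambda|$ resonant vectors. Its Gram matrix has integer entries, hence determinant at least $1$, and its trace is at most $4A^2n$. So its least eigenvalue is at least $(4A^2n)^{-n}$. Consequently
\begin{equation}\label{proj}
|\Pi\om^0|\le\sqrt n\,(4A^2n)^{n/2}\,2\sigma\delta\le K_1\sigma\delta,\qquad K_1=\exp(L^{1/6}).
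\end{equation}
The final bound is trivial if $E=0$.

\medskip\noindent\textbf{Confinement.}
Let $x(t)=\om(t)|_\Lambda-\om^0=\beta\,(I(t)-I(t_0))|_\Lambda$. Let $J'\subset J$ be the largest interval starting at $t_0$ on which $|x|\le\delta/2A$.

Take a unit vector $\xi\in\R^\Lambda$ orthogonal to $E$, and extend it by zero. Let $k\in\cK$ with $k\cdot\xi\ne0$. There are two cases.
\begin{itemize}
\item If $\supp k\subset\Lambda$, then $k$ is not resonant. So $|k\cdot\om|\ge2\delta-2A|x|\ge\delta$ on $J'$.
\item Otherwise $\supp k$ meets both $\Lambda$ and its complement. Then it lies in $B_A(l)$ for some $l\in\partial\Lambda$, and $|k\cdot\om|\ge\rho\ge\delta$ on $J'$.
\end{itemize}
Proposition \ref{cons}(i) applies, with $\xi^*\le2$. As $\xi$ was arbitrary,
\begin{equation}\label{plane}
|x-\Pi x|\le2bK\mu\qquad\text{on }J'.
\end{equation}
On the other hand $\beta\sum_{l\in\Lambda}(h_l(t)-h_l(t_0))=\om^0\cdot x+\frac12|x|^2$. So Proposition \ref{cons}(ii) gives
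\begin{equation}\label{energy}
\bigl|\om^0\cdot x+\tfrac12|x|^2\bigr|\le bK\mu|\Lambda|\qquad\text{on }J'.
\end{equation}
Write $\om^0\cdot x=\Pi\om^0\cdot x+\om^0\cdot(x-\Pi x)$, and note that $|\om^0|\le(1+b)|\Lambda|^{1/2}$. From \eqref{proj}--\eqref{energy} and \eqref{sizes},
\[
\tfrac12|x|^2\le K_1\sigma\delta\,|x|+K_1\mu .
\]
Since $\sqrt\mu\le\eps^{1/4}\le\sigma\delta$, it follows that $|x|\le4K_1\sigma\delta$ on $J'$. This is strictly less than $\delta/2A$. By continuity $J'=J$, and $|x|\le\delta\le\sigma$ on $J$.
\end{proof}

It remains to remove the hypothesis \eqref{hyp}. It concerns sites outside $\Lambda$, which Lemma \ref{trap} does not control. Call a site $j$ \emph{protected} if every block meeting $B_{\sqrt L}(j)$ is shielded.

\begin{proposition}\label{freeze}
If $j$ is protected, then every solution satisfies
\[
|\om_j(t)-\om_j(t')|\le\sigma\qquad\text{whenever }|t-t'|\le T .
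\]
\end{proposition}

\begin{proof}
Let $\tau_n=\sigma^{-n/2}$, and let $n_1=\lceil AL^{1/4}\rceil$ be the first index with $\tau_n\ge T$. Put $r_n=(n_1+1-n)(D+A)$. By \eqref{par2}, $r_0\le\sqrt L$. We prove by induction on $0\le n\le n_1$ that
\begin{equation}\label{ind}
|\om_l(t)-\om_l(t')|\le\eta\qquad\text{for }l\in B_{r_n}(j),\ |t-t'|\le\tau_n .
\end{equation}
For $n=0$ this holds because $|\dot\om_l|\le4db\eps\le\eta$.

Assume \eqref{ind} for some $n<n_1$, and let $l\in B_{r_{n+1}}(j)$. The block of $l$ is shielded, and $B_{D+A}(l)\subset B_{r_n}(j)$. So Lemma \ref{trap} applies to $l$ on every interval of length at most $\tau_n$, and $\om_l$ changes by at most $\sigma$ across it. An interval of length $\tau_{n+1}$ is a union of $\lceil\sigma^{-1/2}\rceil$ such intervals. The total change is at most $2\sigma^{1/2}\le\eta$. This proves \eqref{ind} for $n+1$.

For $n=n_1$, \eqref{ind} gives \eqref{hyp} on every interval of length $T$. A last application of Lemma \ref{trap} finishes the proof.
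\end{proof}

The sets $\Lambda$ used on successive intervals need not be related, so the resonant clusters are free to change. The proposition uses the bound $|a_{jl}|\le1$ only within distance $L$ of the site considered.

\section{Estimates on probability}

For $k\in\cK$ some entry is a nonzero integer, so $\PP(|k\cdot V|<2\delta)\le4\delta$. By \eqref{count},
\begin{equation}\label{prob}
\PP(j\text{ is not $2\delta$-nonresonant for }V)\le4e^{C_1A}\delta .
\end{equation}
We use the following standard path count at two scales.

\begin{lemma}\label{path}
Partition $\Z^d$ into equal cubes. Suppose that each cube is marked with probability at most $p$, by an event that depends only on $V$ in that cube and the adjacent ones. Let $p\le p_0(d)$. Then for every cube and every $n\ge1$, the probability that some path of $n$ cubes starting from it contains at least $n/4$ marked cubes is at most $e^{-n}$.
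\end{lemma}

\begin{proof}
There are at most $3^{dn}$ paths, and $2^n$ subsets of each. Among $n/4$ or more cubes, at least $n/(4\cdot3^d)$ have indices that are congruent modulo $3$ in every coordinate. Their marks are independent. So the probability is at most $\bigl(2\cdot3^dp^{1/(4\cdot3^d)}\bigr)^n$.
\end{proof}

By \eqref{prob}, a block is irregular with probability at most $4(A+1)^de^{-A}$, which tends to $0$ with $\eps$. By Lemma \ref{path}, a block fails to be shielded with probability at most $e^{-n_0}$. Hence
\begin{equation}\label{prot}
\PP(j\text{ is not protected})\le(2\sqrt L+1)^de^{-n_0}.
\end{equation}

For the second scale, let $\ell=\lceil L\rceil$ and $\delta_*=L^{-d-1}$. The cubes $\ell z+[0,\ell)^d$, $z\in\Z^d$, are called \emph{cells}. A cell is \emph{good} if all its sites are protected and $2\delta_*$-nonresonant for $V$. Otherwise it is \emph{bad}. This event depends only on $V$ within distance $\sqrt L+D+2A\le\ell$ of the cell. By \eqref{prob}, \eqref{prot} and \eqref{sizes},
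\[
\PP(\text{a given cell is bad})\le\ell^d\bigl((2\sqrt L+1)^de^{-n_0}+4L^{1/20}\delta_*\bigr),
\]
which tends to $0$ with $\eps$. So Lemma \ref{path} applies to bad cells.

Let $\nu$ be the least positive integer with the following property: for every $z\in\Z^d$ and every
\begin{equation}\label{nu}
n\ge\nu+(d+1)\log(2+|z|),
\end{equation}
each path of $n$ cells starting from the cell $z$ contains fewer than $n/4$ bad cells. Summing the bound $e^{-n}$ over $n$ and $z$ gives
\[
\PP(\nu>s)\le C(d)e^{-s}.
\]
The variable $\nu$ depends only on $V$ and $\eps$.

\section{Proof of Theorems 1.1--1.3}

Since $\bar q(-t)$ is a solution whenever $q(t)$ is, it suffices to consider $t\ge0$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\delta=\exp(-L^{2/3})$. By \eqref{prob} and \eqref{prot}, with the stated probability every site of $B_r(0)$ is protected and $2\delta$-nonresonant for $V$. Let $|j|\le r$ and $0\le t\le T$.

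If $|\beta|\ge\delta/2A$, Proposition \ref{freeze} gives $|I_j(t)-I_j(0)|\le2A\sigma/\delta$.

If $|\beta|<\delta/2A$, then $j$ is $\delta$-nonresonant for $\om$ at all times. Proposition \ref{cons}(i), with $\xi$ the indicator function of $j$, gives $|I_j(t)-I_j(0)|\le K\eps^{1/2}$.

Both bounds are less than $(2r+1)^{-d}e^{-\sqrt L}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We measure distance in such a way that resonant cells are crossed at no cost. Fix $j_0$, and let $S$ be a set of cells. The \emph{cost} of a path of cells is the number of its steps with neither end in $S$. Let $u_S(j)$ be the least cost of a path from a cell meeting $B_{j_0}(0)$ to the cell of $j$. The values of $u_S$ on two adjacent cells differ by at most $1$, and they coincide if one of the two cells is in $S$.

Let $S_0$ be the set of bad cells, and write $u=u_{S_0}$. Then $u=0$ on $B_{j_0}(0)$, and $u(j)\le|j|/\ell+1$. Put $n_*=\nu+(d+1)\log(3+j_0)$. If an optimal path to $j$ has $n$ cells, then $|j|<j_0+n\ell$. If $n\ge n_*$, then by \eqref{nu} the path has fewer than $n/4$ bad cells, so its cost is at least $n/2-1$. In either case
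\begin{equation}\label{dist}
|j|<j_0+\ell\,\bigl(2u(j)+2+n_*\bigr).
\end{equation}

\medskip\noindent\textbf{One time step.}
Let $J=[t_0,t_1]$ have length at most $T$. Let $S$ consist of $S_0$ and of the cells containing a site with $|\beta|I_j(t_0)>\delta_*/4A$. At most $4Ab/\delta_*$ cells are added, and each lowers the cost of a path by at most $2$. Thus
\begin{equation}\label{compare}
u-N_1\le u_S\le u,\qquad N_1=L^{d+2}.
\end{equation}
In particular $u_S(j)\to\infty$ as $|j|\to\infty$.

Let $\xi=\phi(u_S)$, where the function $\phi$ is eventually constant. Let $k\in\cK$ with $k\cdot\xi\ne0$. Since $\sum k_j=0$, the function $u_S$ is not constant on $\supp k$. The cells meeting $\supp k$ are pairwise adjacent, so none of them belongs to $S$. Therefore $|k\cdot V|\ge2\delta_*$, and every site of $\supp k$ is protected and has $|\beta|I_j(t_0)\le\delta_*/4A$. By Proposition \ref{freeze},
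\[
|k\cdot\om(s)|\ge2\delta_*-2A\Bigl(\frac{\delta_*}{4A}+\sigma\Bigr)\ge\delta_*\qquad\text{for }s\in J .
\]
We may apply Proposition \ref{cons}(i) with $\delta=\delta_*$. Since $K\eps\delta_*^{-3}\le\eps^{1/2}$, we get
\begin{equation}\label{step}
\xi\cdot I(t)\le\xi\cdot I(t_0)+\eps^{1/2}\sup_{s\in J}\xi^*\cdot I(s)\qquad\text{for }t\in J .
\end{equation}
To estimate $\xi^*$, note that $u_S$ varies by at most $1$ on each cube $B_{A+1}(j)$.

\medskip\noindent\textbf{The tail.}
Divide $[0,t]$ into $n=\lfloor t/T\rfloor+1$ intervals of length at most $T$. For $a\ge0$ let
\[
\phi_a(y)=\min\bigl\{1,\max\{0,(y-a)/n\}\bigr\}.
\]
For $\xi=\phi_a(u_S)$ we have $\xi^*\le1/n$. By \eqref{compare}, $\phi_{a+N_1}(u)\le\xi\le\phi_a(u)$. So on each of the $n$ intervals, \eqref{step} gives
\[
\phi_{a+N_1}(u)\cdot I(t_1)\le\phi_a(u)\cdot I(t_0)+\eps^{1/2}/n .
\]
The set $S$ no longer appears, and we can iterate:
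\[
\phi_{nN_1}(u)\cdot I(t)\le\phi_0(u)\cdot I(0)+\eps^{1/2}\le\sum_{|j|>j_0}I_j(0)+\eps^{1/2}.
\]
By \eqref{dist}, $\phi_{nN_1}(u(j))=1$ as soon as
\[
|j|-j_0\ge\ell\,\bigl(2n(N_1+1)+2+n_*\bigr).
\]
The right side is at most $L^{d+4}(\nu+\log(2+j_0)+t/T)$, which is at most $N$ by \eqref{sizes}. This proves \eqref{tail}.

\medskip\noindent\textbf{The second moment.}
Now take $\xi=\min\{u_S,U\}^2$, with $U$ a positive integer. Put $X(s)=(\xi\cdot I(s))^{1/2}$ and $\bar X=\sup_JX$. We have $\xi^*\le2\xi^{1/2}+1$, so $\xi^*\cdot I\le2X+1$ by the Cauchy--Schwarz inequality. Then \eqref{step} gives
\[
\bar X^2\le X(t_0)^2+\eps^{1/2}(2\bar X+1),
\]
and hence $\bar X\le X(t_0)+1$. Letting $U\to\infty$ and using \eqref{compare}, we find
\[
\|u\,q(t_1)\|_{\ell^2}\le\|u\,q(t_0)\|_{\ell^2}+N_1+1 .
\]
Iterating over the $n$ intervals and using \eqref{dist},
\begin{equation}\label{mom}
\bigl\||j|\,q(t)\bigr\|_{\ell^2}\le j_0+\ell\,\bigl(2\|u\,q(0)\|_{\ell^2}+2n(N_1+1)+2+n_*\bigr).
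\end{equation}
Divide by $t$ and let $t\to\infty$. The right side tends to $2\ell(N_1+1)/T\le1/T_\eps$. This proves \eqref{speed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
For $r=2^m$ put $\eps=r^{-\tau/2}$, $a_{jl}=\eps_{jl}/\eps$ and $j_0=2r$. We have $\PP(\nu(\eps,V)>m)\le C(d)e^{-m}$ for large $m$. By the Borel--Cantelli lemma, almost surely $\nu\le m$ for all large $m$. This event does not depend on $\beta$ or on the solution.

Given $\beta$ and a solution, rescale so that \eqref{norm} holds with some $b$. Take $m$ large. Then $\eps<\eps_0(d,b)$, and $|a_{jl}|\le1$ outside $B_r(0)$. The weights $\xi$ in the proof of \eqref{mom} vanish on $B_{2r}(0)$. By the locality noted after Propositions \ref{cons} and \ref{freeze}, that proof uses the bound on $a_{jl}$ only for $|j|\ge2r-2L>r$. So \eqref{mom} remains valid.

For $0\le t\le T_\eps$ we have $n=1$, and every term in \eqref{mom} other than $j_0$ is bounded by a power of $\log r$. Thus, for large $m$,
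\[
\bigl\||j|\,q(t)\bigr\|_{\ell^2}\le3r\qquad\text{for }0\le t\le T_\eps .
\]
Here $\log T_\eps=\frac{c\tau}2\log r\,\log\bigl(\frac\tau2\log r\bigr)$. Given a large $t$, choose the least $m$ with $T_\eps\ge t$. Then $\log r\le C(d,\tau)\log t/\log\log t$, and the theorem follows.
\end{proof}

\begin{thebibliography}{DGHH}

\bibitem[AM]{AM} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, Commun. Math. Phys. 157, 245--278 (1993).

\bibitem[Bam]{Bam} D. Bambusi, Exponential stability of breathers in Hamiltonian networks of weakly coupled oscillators, Nonlinearity 9, 433--457 (1996).

\bibitem[Bas]{Bas} D. M. Basko, Weak chaos in the disordered nonlinear Schr\"odinger chain: destruction of Anderson localization by Arnold diffusion, Ann. Phys. 326, 1577--1655 (2011).

\bibitem[BFG]{BFG} G. Benettin, J. Fr\"ohlich and A. Giorgilli, A Nekhoroshev-type theorem for Hamiltonian systems with infinitely many degrees of freedom, Commun. Math. Phys. 119, 95--108 (1988).

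\bibitem[BG]{BG} G. Benettin and G. Gallavotti, Stability of motions near resonances in quasi-integrable Hamiltonian systems, J. Stat. Phys. 44, 293--338 (1986).

\bibitem[BW1]{BW1} J. Bourgain and W.-M. Wang, Diffusion bound for a nonlinear Schr\"odinger equation, Ann. of Math. Stud. 163, 21--42 (2007).

\bibitem[BW2]{BW2} J. Bourgain and W.-M. Wang, Quasi-periodic solutions of nonlinear random Schr\"odinger equations, J. Eur. Math. Soc. 10, 1--45 (2008).

\bibitem[CS]{CS} H. Cong and Y. Shi, Diffusion bound for the nonlinear Anderson model, arXiv:2008.10171.

\bibitem[CSW]{CSW} H. Cong, Y. Shi and W.-M. Wang, Long-time Anderson localization for the nonlinear quasi-periodic Schr\"odinger equation on $\Z^d$, arXiv:2309.15706.

\bibitem[CSZ]{CSZ} H. Cong, Y. Shi and Z. Zhang, Long-time Anderson localization for the nonlinear Schr\"odinger equation revisited, J. Stat. Phys. 182 (2021), arXiv:2006.04332.

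\bibitem[DGHH]{DGHH} W. De Roeck, L. Giacomin, A. Hannani and F. Huveneers, Sub-power law decay of the wave packet maximum in disordered anharmonic chains, arXiv:2502.02344.

\bibitem[DH]{DH} W. De Roeck and F. Huveneers, Asymptotic localization of energy in nondisordered oscillator chains, Comm. Pure Appl. Math. 68, 1532--1568 (2015).

\bibitem[FKS]{FKS} S. Flach, D. O. Krimer and Ch. Skokos, Universal spreading of wave packets in disordered nonlinear systems, Phys. Rev. Lett. 102, 024101 (2009).

\bibitem[FS]{FS} J. Fr\"ohlich and T. Spencer, Absence of diffusion in the Anderson tight binding model for large disorder or low energy, Commun. Math. Phys. 88, 151--184 (1983).

\bibitem[FSW]{FSW} J. Fr\"ohlich, T. Spencer and C. E. Wayne, Localization in disordered, nonlinear dynamical systems, J. Stat. Phys. 42, 247--274 (1986).

\bibitem[GMP]{GMP} Ya. Gol'dsheid, S. Molchanov and L. Pastur, A pure point spectrum of the stochastic one-dimensional Schr\"odinger operator, Funct. Anal. Appl. 11, 1--8 (1977).

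\bibitem[LW]{LW} W. Liu and W.-M. Wang, Nonlinear Anderson localized states at arbitrary disorder, arXiv:2201.00173.

\bibitem[Ne]{Ne} N. N. Nekhoroshev, An exponential estimate of the time of stability of nearly-integrable Hamiltonian systems, Russian Math. Surveys 32, no. 6, 1--65 (1977).

\bibitem[Po]{Po} J. P\"oschel, Nekhoroshev estimates for quasi-convex Hamiltonian systems, Math. Z. 213, 187--216 (1993).

\bibitem[PS]{PS} A. S. Pikovsky and D. L. Shepelyansky, Destruction of Anderson localization by a weak nonlinearity, Phys. Rev. Lett. 100, 094101 (2008).

\bibitem[WZ]{WZ} W.-M. Wang and Z. Zhang, Long time Anderson localization for the nonlinear random Schr\"odinger equation, J. Stat. Phys. 134, 953--968 (2009).

\end{thebibliography}

\end{document}
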